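\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{\textup{(\arabic{enumi})}}

\newcommand{\LL}{\mathbb{L}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
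\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\DdR}{\mathbf{D}_{\mathrm{dR}}}
\newcommand{\Dst}{\mathbf{D}_{\mathrm{st}}}
\newcommand{\Dpst}{\mathbf{D}_{\mathrm{pst}}}
\newcommand{\Est}{\mathcal{E}_{\mathrm{st}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}

\title{\textsc{Crystallinity at one point and Shankar's conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textsc{Abstract.} We determine the ranks in which the crystallinity of a $p$-adic local system is detected by a single point. The base is the generic fibre of a smooth connected $p$-adic formal scheme, and the coefficients are unramified over $\QQ_p$. In rank at most $p-2$, a local system that is crystalline at one rational point is crystalline. In rank at most $p$, a local system that is potentially crystalline at one point is so at all points. Both bounds are optimal. In particular, Shankar's rigidity conjecture is false: for every $p$, we construct an abelian scheme over a projective curve with good reduction which has potentially good reduction at some points and not at others. We also give a criterion valid in every rank, and show that on a proper variety with good reduction, geometrically irreducible local systems of rank at most $p-2$ are crystalline up to a twist.

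\section{Introduction}

A basic problem of relative $p$-adic Hodge theory is to decide how little one needs to know about a local system in order to conclude that it is crystalline. For the de Rham property the answer is as strong as possible: by a theorem of Liu and Zhu \cite{LZ17}, one classical point suffices. The known criteria for crystallinity ask for much more. The purity theorem of Tsuji, Moon \cite{Moo24} and Abhinandan \cite[Theorem 1.7]{Abh23} requires crystallinity over the completed local field at the generic point of the special fibre. The criterion of Guo and Yang \cite{GY24} requires it at a large infinite set of classical points.

A one-point criterion cannot hold without hypotheses, as noted in \cite[Remark 1.4]{LZ17}. Shankar conjectured that it does hold for \emph{potential} crystallinity on projective varieties with good reduction (see \cite{DY25}). In this article we show that both questions are governed by the rank, and we find the exact bound in each case.

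\subsection{Crystallinity at one point}

Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$ with perfect residue field $k$. Let $\fX$ be a smooth $p$-adic formal scheme over $O_K$ with geometrically connected special fibre, and let $X$ be its generic fibre. A \emph{local system} is a lisse sheaf of finite free $\ZZ_p$-modules. The letter $E$ always denotes a finite \emph{unramified} extension of $\QQ_p$, and an \emph{$E$-local system of rank $n$} is a lisse sheaf of free $O_E$-modules of rank $n$. For a classical point $y$, we write $\LL_y$ for the rational Galois representation of the residue field $K(y)$ obtained from $\LL$.

\subsubsection{Main results}

\begin{thm}[Corollary \ref{cor:onepoint} \& Proposition \ref{prop:sharp}]\label{intro:onepoint}
Let $\LL$ be an $E$-local system on $X$ of rank $n\leqslant p-2$, and let $x\in X(K)$. Then $\LL$ is crystalline (resp.\ semistable) if and only if $\LL_x$ is crystalline (resp.\ semistable). For every $p$ this fails for $n=p-1$, with $E=\QQ_p$ and $\fX$ an elliptic curve.
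\end{thm}

No properness is assumed, and nothing is assumed about $\LL$ away from $x$. On a small affine base the notion of crystallinity agrees with Brinon's \cite{Bri08} (see \cite[Appendix A]{DLMS24}). So \cite[Theorem 1.5]{Abh23} yields the following:

\begin{cor}
Let $R$ be the $p$-adic completion of an \'etale algebra over $W(k)\langle X_1^{\pm1},\ldots,X_d^{\pm1}\rangle$ with geometrically integral special fibre, and let $x\colon R\to W(k)$ be a section. A finite free $\ZZ_p$-representation of $\pi_1^{\textup{\'et}}(R[1/p])$ of rank at most $p-2$ comes from a relative Wach module if and only if its specialisation at $x$ is a lattice in a crystalline representation.
\end{cor}

In higher rank, the only obstruction is a radius of convergence. We call a vector bundle with integrable connection on $X$ \emph{convergent} if, over the completion of $\Kbar$, it has a basis of horizontal sections on every residue polydisc.

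\begin{thm}[Corollary \ref{cor:convergent}]\label{intro:convergent}
A de Rham local system $\LL$ on $X$, of any rank, becomes semistable after a finite extension of $K$ if and only if $\DdR(\LL)$ is convergent. For $x\in X(K)$, it is crystalline if and only if $\LL_x$ is crystalline and $\DdR(\LL)$ is convergent.
\end{thm}

For irreducible local systems on a proper base, even the condition at one point can be dropped.

\begin{thm}[Theorem \ref{thm:twist}]\label{intro:twist}
Assume that $K$ is finite over $\QQ_p$. Let $\cX$ be a smooth proper $O_K$-scheme with geometrically connected fibres and a $K$-point. Let $\LL$ be an $E$-local system on $\cX_K$ of rank $n\leqslant p-2$ such that $\LL\otimes_{O_E}\overline{\QQ}_p$ is irreducible on $\cX_{\Kbar}$. Then $\LL\otimes\chi$ is crystalline for some continuous character $\chi\colon G_K\to\overline{\QQ}_p^{\times}$.
\end{thm}

\subsubsection{Strategy for the proof of Theorem \ref{intro:onepoint}}

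After enlarging $K$ and localising on $\fX$ in the \'etale topology, a de Rham local system becomes semistable on a Galois cover whose group is a $p$-group. So the inertia group at a classical point acts on $\Dpst$ through a $p$-group. But $\Dpst$ is a vector space over an absolutely unramified field $F$, however ramified the point is, and $\GL_n(F)$ has no element of order $p$ for $n\leqslant p-2$. Hence the cover is not needed. Purity then gives semistability on all of $\fX$ over an extension of $K$. What remains is the action of a finite group and of a monodromy operator on an $F$-isocrystal, and both can be read off one fibre.

\subsection{Shankar's conjecture}

\begin{conj}[Shankar]\label{conj}
Let $\cX$ be a smooth projective $O_K$-scheme with geometrically connected fibres. A local system on $\cX_K$ which is potentially crystalline at one classical point is potentially crystalline at all classical points.
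\end{conj}

\begin{thm}[Corollary \ref{cor:shankar}]\label{intro:shankar}
Let $\LL$ be an $E$-local system on $X$ of rank $n\leqslant p$. If $\LL$ is potentially crystalline at one classical point, then it is so at all classical points.
\end{thm}

\begin{thm}[Theorem \ref{thm:counter}]\label{intro:counter}
For every prime $p$ there are a finite extension $K/\QQ_p$, a smooth projective curve $\cX$ over $O_K$ with geometrically connected fibres, and an abelian scheme $A$ over $\cX_K$ which has potentially good reduction at some closed points but not at others. Conjecture \ref{conj} fails for $T_pA$, and for an $E$-local system of rank $p+1$ with suitable $E$.
\end{thm}

The abelian scheme comes from the Jacobians of the curves
\begin{equation}\label{eq:curve}
C_t\colon\quad w^{\ell}=\frac{z\,(z^p-t)}{(z-1)^p},
\end{equation}
where $\ell$ is a prime not dividing $p(p^2-1)$. When $t$ tends to $1$ in characteristic zero, one root of $z^p-t$ meets the pole $z=1$, and the Jacobian does not degenerate. When $t$ is congruent to $1$ in residue characteristic $p$, all $p$ roots meet the pole and cancel it, and the Jacobian does degenerate.

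\begin{rem}
Conjecture \ref{conj} is stated as a theorem in \cite[Theorem 1.5]{DY25}, and is recalled as such in \cite{DMY26}. Theorem \ref{intro:counter} contradicts that statement; we do not identify the step of its proof that fails. Our construction, in Section \ref{sec:counter} and Lemma \ref{lem:cluster}, is elementary and independent of the rest of the article. It also answers negatively the question of \cite{DY25} whether potentially good reduction spreads from one fibre to all fibres of a smooth proper family over $\cX_K$. The example of rank $p+1$ has $E\neq\QQ_p$, and we do not claim that the bound in Theorem \ref{intro:shankar} is optimal for each fixed $E$.
\end{rem}

\subsection{Relation to previous works}

The closest earlier result to Theorem \ref{intro:onepoint} is \cite[Theorem 1.1]{DY25}, where $\LL$ is assumed to be semistable on all of $X$. An $\ell$-adic analogue for proper schemes, with $p$ prime to the order of $\GL_n(\mathbb{F}_\ell)$, is due to Oswal, Shankar and Zhu \cite{OSZ23}; see the introduction of \cite{DY25}.

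The method of passing to a generic cover and descending along it with an equivariant $F$-isocrystal is that of Guo and Yang \cite{GY24}. They control the group of the cover by assuming semistability at many points. We control it by the rank or by the connection. Proposition \ref{prop:constancy}(2) and Lemma \ref{lem:node} are essentially \cite[Theorems 1.1 \& 1.4]{DY25}, and Proposition \ref{prop:constancy}(3) is a form of \cite[Theorem 7.7]{GY24}. We include their proofs, so nothing here depends on \cite{DY25}.

Lawrence and Li \cite{LL21} showed that a de Rham local system need not become semistable after extending $K$. Shimizu \cite{Shi22} showed that it does when the base is a torus and the connection is globally trivial. Theorem \ref{intro:convergent} gives the necessary and sufficient condition. Theorem \ref{intro:twist} is a crystalline version of Petrov's theorem \cite{Pet23}, which it uses. It should be compared with the work of Esnault and Groechenig \cite{EG20}, who obtain crystalline local systems from rigid ones for all sufficiently large $p$.

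The local monodromy theorem of \cite{DMY26, Du26} is needed only for the ranks $p-1$ and $p$ in Theorem \ref{intro:shankar}.

\subsection{Setup and notations}

Formal schemes are $p$-adic, separated and quasi-compact, and their generic fibres are denoted by the corresponding roman letters. We fix a uniformiser $\pi$ of $K$. The \emph{Shilov field} of an irreducible component of the special fibre of a semistable formal scheme is the fraction field of the completed local ring at its generic point. Crystalline and semistable local systems are understood as in \cite[Definition 4.4]{GY24}. We call $\LL$ \emph{$\Kbar$-semistable} if its pullback to $X_{K'}$ is semistable with respect to $\fX_{O_{K'}}$ for some finite extension $K'/K$.

Let $\breve K$ be the completed maximal unramified extension of $K$. Crystallinity and semistability of a Galois representation depend only on its restriction to inertia. By Theorem \ref{thm:known}(3) below, these properties of a local system therefore descend from $X_{\breve K}$ to $X$. So \emph{in Sections \ref{sec:prelim}--\ref{sec:shankar} and Lemma \ref{lem:dwork} we assume that $k$ is algebraically closed}, unless stated otherwise, and we set $F:=W(k)[1/p]$.

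\medskip
\noindent\textbf{Outline of the paper.} Section \ref{sec:prelim} collects what we need about semistable local systems. In Section \ref{sec:tame} we prove the positive part of Theorem \ref{intro:onepoint}, as well as Theorems \ref{intro:convergent} and \ref{intro:twist}. Section \ref{sec:shankar} proves Theorem \ref{intro:shankar}, and Section \ref{sec:counter} contains the counterexamples. Two technical lemmas are proved in the appendix.

\section{Semistable local systems}\label{sec:prelim}

\subsection{Inertial types}

Let $K'/K$ be finite and let $V$ be a de Rham representation of $G_{K'}$. By \cite{Ber02}, the $F$-vector space $\Dpst(V)$ has dimension $\dim_{\QQ_p}V$. It carries operators $\varphi$ and $N$ with $N\varphi=p\varphi N$, and an $F$-linear action of $G_{K'}$ with finite image which commutes with them. The representation is semistable if and only if this action is trivial, and potentially crystalline if and only if $N=0$. We call $V$ \emph{tame} if the image of $G_{K'}$ has order prime to $p$, that is, if wild inertia acts trivially on $\Dpst(V)$. Tameness is preserved by finite extensions of $K'$.

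\begin{lem}\label{lem:type}
Let $V$ be an $E$-linear de Rham representation of $G_{K'}$ of dimension $n$.
\begin{enumerate}
\item If $n\leqslant p-2$, then $V$ is tame.
\item If $n\leqslant p$ and $V$ is not potentially crystalline, then $\End_E(V)$ is tame.
\end{enumerate}
\end{lem}
\begin{proof}
As $E$ is unramified, $\Dpst(V)=\bigoplus_{\sigma\colon E\to F}D_\sigma$ with $\dim_FD_\sigma=n$. The summands are stable under $G_{K'}$ and $N$, and $\varphi$ permutes them transitively. Let $P$ be the image of wild inertia, a finite $p$-group. The $p$-th cyclotomic polynomial is irreducible over $F$. So a non-trivial representation of $P$ over $F$ has dimension at least $p-1$, which proves (1).

In (2), the operator $N$ is non-zero on some $D_\sigma$, hence on all of them. A multiplicity-free $F[P]$-module has no non-zero nilpotent endomorphism. So some irreducible representation occurs twice in $D_\sigma$. If $p$ is odd and $P$ acts non-trivially on $D_\sigma$, then
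\[
n\geqslant\min\{2+(p-1),\,2(p-1)\}=p+1,
\]
which is excluded. If $p=2$, then $n=2$ and $P$ acts on $D_\sigma$ by scalars. In both cases $P$ acts trivially on $\Dpst(\End_EV)=\bigoplus_\sigma\End_F(D_\sigma)$.
\end{proof}

\subsection{Known results}

The next two theorems hold for any perfect $k$.

\begin{thm}\label{thm:known}
Let $\LL$ be a local system on the generic fibre $Y$ of a semistable (for instance, smooth) formal scheme $\fY$ over $O_K$.
\begin{enumerate}
\item \textup{(\cite[Theorem 1.3]{LZ17}, see also \cite{DLLZ23})} If $Y$ is geometrically connected and $\LL$ is de Rham at one classical point, then $\LL$ is a de Rham local system, and is de Rham at all classical points.
\item \textup{(\cite[Theorem 1.1]{DLMS26})} $\LL$ is semistable if and only if its restriction to every Shilov field of $\fY$ is semistable.
\item \textup{(\cite[Theorem 1.1]{GY24})} $\LL$ is semistable if and only if it is so at all classical points. If $\fY$ is smooth, the same holds for crystallinity.
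\item \textup{(\cite{Ohk13, Mor14}, see \cite[Section 1.4]{GY24})} If $\LL$ is de Rham, then its restriction to a Shilov field becomes semistable over a finite extension of that field.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem 1.10]{GY24}}]\label{thm:RH}
To a semistable local system $\LL$ on the generic fibre of a smooth formal scheme $\fY$ one can functorially attach an $F$-isocrystal $\Est(\LL)$ on the special fibre, with a nilpotent endomorphism $N$ of the underlying isocrystal, such that:
\begin{enumerate}
\item it commutes with pullback along morphisms of smooth formal schemes, which may involve a finite extension of the base field, compatibly with composition;
\item for $\fY=\Spf O_K$ it is $\Dst$;
\item its realisation on $Y$ is $\DdR(\LL)$ as a vector bundle with connection, compatibly with pullbacks.
\end{enumerate}
\end{thm}

We only use the vanishing of $N$, so its normalisation plays no role. We also use two standard facts from \cite{Ogu84}. An $F$-isocrystal $\cE$ is a convergent isocrystal, so its realisation on the residue polydisc of a closed point $z$ is canonically the trivial connection with fibre $\cE_z$. Moreover, on a smooth connected variety, an endomorphism of the isocrystal $\cE$ which vanishes at one closed point is zero.

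\subsection{Descent}

\begin{lem}\label{lem:descent}
Let $K'/K$ be finite and let $\fV$ be a smooth connected formal scheme over $O_{K'}$. Let $\Gamma$ be a finite group of $O_K$-automorphisms of $\fV$ acting trivially on its special fibre, and let $V\to W$ be a finite \'etale Galois cover with group $\Gamma$. Let $\LL$ be a local system on $W$ such that $\LL|_V$ is semistable. Then $\Gamma$ acts on $\cE:=\Est(\LL|_V)$, and the following hold:
\begin{enumerate}
\item Let $v\in V$ be a classical point with image $w\in W$ and specialisation $z$. Then $\cE_z=\Dpst(\LL_w)$, and $G_{K(w)}$ acts on it through $\Gal(K(v)/K(w))\subset\Gamma$.
\item If $\Gamma$ acts trivially on one closed fibre of $\cE$, then $\LL$ is semistable at every classical point of $W$.
\end{enumerate}
\end{lem}
\begin{proof}
The local system $\LL|_V$ is $\Gamma$-equivariant, hence so is $\cE$ by Theorem \ref{thm:RH}(1). As $\Gamma$ fixes the special fibre, this is an action by automorphisms of $\cE$. The stabiliser of $v$ is $\Gal(K(v)/K(w))$, and $\Spf O_{K(v)}\to\fV$ is equivariant for it. So (1) follows from Theorem \ref{thm:RH}(1) and (2). In (2), each $\gamma-1$ vanishes at one point, hence everywhere, and we conclude by (1).
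\end{proof}

\begin{prop}\label{prop:constancy}
Let $\LL$ be a $\Kbar$-semistable local system on $X$.
\begin{enumerate}
\item The connection $\DdR(\LL)$ is convergent. This holds for any perfect $k$.
\item $\LL$ is potentially crystalline either at all classical points or at none.
\item If $\LL_x$ is semistable (resp.\ crystalline) for some $x\in X(K)$, then so is $\LL$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a finite Galois extension $K'/K$ over which $\LL$ is semistable, and set $\cE:=\Est(\LL_{K'})$. Claim (1) follows from Theorem \ref{thm:RH}(3). For the other claims, apply Lemma \ref{lem:descent} to $X_{K'}\to X$ and $\Gamma=\Gal(K'/K)$.

The representation $\LL_y$ is potentially crystalline if and only if $N$ vanishes on the fibre of $\cE$ at the specialisation of $y$. This does not depend on $y$, which gives (2).

The point of $X_{K'}$ above $x$ has stabiliser $\Gamma$. So if $\LL_x$ is semistable, then $\Gamma$ acts trivially on one fibre of $\cE$, and $\LL$ is semistable at all classical points. If $\LL_x$ is crystalline, then $\LL$ is moreover potentially crystalline at all classical points by (2), hence crystalline at all of them. Now (3) follows from Theorem \ref{thm:known}(3).
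\end{proof}

\subsection{Generic semistability}

The following is a variant of the construction in \cite[Section 6]{GY24}.

\begin{prop}\label{prop:generic}
Let $\LL$ be a de Rham local system on $X$. After a finite extension of $K$, there are a non-empty open $\fU\subset\fX$ and finite surjective morphisms $\fV\to\fW\to\fU$ of smooth connected formal schemes over $O_K$ such that:
\begin{enumerate}
\item $\fW\to\fU$ is \'etale;
\item $V\to W$ is an \'etale Galois cover whose group $P$ is a $p$-group, and $P$ acts on $\fV$, trivially on the special fibre;
\item $\LL|_V$ is semistable.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $\fX=\Spf R$. Let $L$ be its Shilov field. By Theorem \ref{thm:known}(4), $\LL$ is semistable over a finite Galois extension $L'/L$. The residue field of $L'$ is finitely generated over $k$, so its largest perfect subfield is $k$. By Epp's theorem \cite{Epp73}, there is a finite extension $K'/K$ such that $L'K'$ has ramification index one over $K'$. We replace $K,L,L'$ by $K',LK',L'K'$, so that $\pi$ is a uniformiser of $L'$. The inertia subgroup $P\subset\Gal(L'/L)$ is then a $p$-group, and $L_1:=(L')^P$ is unramified over $L$.

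The ring $O:=\varinjlim_{f\notin\pi R}R\langle1/f\rangle$ is a henselian discrete valuation ring with completion $O_L$. So $O_{L_1}\subset O_{L'}$ are the completions of finite free $O$-algebras. For suitable $f$, these descend to finite free $R\langle1/f\rangle$-algebras $S_1\subset S$, where $S_1$ is \'etale, $P$ acts on $S$, and $S[1/p]$ is \'etale and Galois over $S_1[1/p]$ with group $P$.

The ring $S/\pi$ is a domain whose fraction field is the residue field of $L'$. So $P$ acts trivially on it, and after changing $f$ it is smooth over $k$. Put $\fU:=\Spf R\langle1/f\rangle$, $\fW:=\Spf S_1$ and $\fV:=\Spf S$. The Shilov field of $\fV$ is $L'$, so (3) follows from Theorem \ref{thm:known}(2).
\end{proof}

\section{Tame implies semistable}\label{sec:tame}

In this section we prove the following theorem and derive our criteria from it.

\begin{thm}\label{thm:tame}
Let $\LL$ be a de Rham local system on $X$ and let $\fX^\circ\subset\fX$ be a non-empty open. Assume that one of the following holds:
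\begin{enumerate}
\item $\LL$ is tame at every classical point of $X^\circ$;
\item the restriction of $\DdR(\LL)$ to $X^\circ$ is convergent.
\end{enumerate}
Then $\LL$ is $\Kbar$-semistable.
\end{thm}

\subsection{Proof of Theorem \ref{thm:tame}}

Both hypotheses are preserved by finite extensions of $K$. So we may take $\fV\to\fW\to\fU\subset\fX^\circ$ and $P$ as in Proposition \ref{prop:generic}. We claim that $\LL$ is semistable at every classical point $w$ of $W$.

Assume (1). By Lemma \ref{lem:descent}(1), the group $G_{K(w)}$ acts on $\Dpst(\LL_w)$ through a subgroup of $P$. As $\LL_w$ is tame, the action is trivial.

Assume (2). Let $z$ be a closed point of the special fibre of $\fV$, and let $D\subset V$ be its residue polydisc, which is stable under $P$. Set $\cE:=\Est(\LL|_V)$. By Theorem \ref{thm:RH}(3), the space of horizontal sections of $\DdR(\LL|_V)$ on $D$ is $P$-equivariantly isomorphic to $K\otimes_F\cE_z$. Now $D$ maps to a residue polydisc of $U$, on which $\DdR(\LL)$ has a horizontal basis. The pullback of this basis is fixed by $P$. So $P$ acts trivially on $\cE_z$, and the claim follows from Lemma \ref{lem:descent}(2).

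Since $\fW\to\fU$ is finite \'etale and $k$ is algebraically closed, each classical point of $U$ lifts to a point of $W$ with the same residue field. So $\LL|_U$ is semistable by Theorem \ref{thm:known}(3). Finally, $\fU$ and $\fX$ have the same Shilov field, so $\LL$ is semistable by Theorem \ref{thm:known}(2). \qed

\subsection{Consequences of Theorem \ref{thm:tame}}

\begin{cor}\label{cor:onepoint}
Let $\LL$ be an $E$-local system on $X$ of rank $n\leqslant p-2$ which is de Rham at one classical point. Then $\LL$ is $\Kbar$-semistable, and it is potentially crystalline at all classical points or at none. If $\LL_x$ is crystalline (resp.\ semistable) for one $x\in X(K)$, then so is $\LL$.
\end{cor}
\begin{proof}
By Theorem \ref{thm:known}(1) and Lemma \ref{lem:type}(1), $\LL$ is de Rham and is tame at all classical points. Apply Theorem \ref{thm:tame} and Proposition \ref{prop:constancy}.
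\end{proof}

\begin{rem}
The same conclusions hold in any rank if the monodromy of $\LL$ lies in $G(\QQ_p)$, where $G$ is a connected linear algebraic group and $G(F)$ has no element of order $p$. Indeed, at a classical point $\Dpst$ defines a fibre functor over $F$ on the representations of $G$. By Steinberg's theorem \cite{Ste65} we have $H^1(F,G)=1$, so it is isomorphic to the standard fibre functor. Hence inertia acts through a finite subgroup of $G(F)$, and $\LL$ is tame at that point.
\end{rem}

\begin{cor}\label{cor:convergent}
A de Rham local system $\LL$ on $X$ is $\Kbar$-semistable if and only if $\DdR(\LL)$ is convergent. In that case, for $x\in X(K)$, it is crystalline if and only if $\LL_x$ is.
\end{cor}
\begin{proof}
Combine Theorem \ref{thm:tame} with Proposition \ref{prop:constancy}(1) and (3).
\end{proof}

\begin{thm}\label{thm:twist}
Let $K$ be finite over $\QQ_p$, let $\cX$ be smooth and proper over $O_K$ with geometrically connected fibres, and let $x\in\cX(K)$. Let $\LL$ be an $E$-local system on $\cX_K$ of rank $n\leqslant p-2$ which is absolutely irreducible on $\cX_{\Kbar}$. Then some twist of $\LL$ by a character $G_K\to\overline{\QQ}_p^{\times}$ is crystalline.
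\end{thm}
\begin{proof}
Let $\fX$ be the completion of $\cX$ and put $F:=W(\overline k)[1/p]$. Petrov's theorem \cite{Pet23} says that a geometrically irreducible $\overline{\QQ}_p$-local system on a smooth variety over $K$ becomes de Rham after twisting by a character of $G_K$. So there are a finite extension $E'/E$, possibly ramified, and a character $\chi_1\colon G_K\to O_{E'}^\times$ such that $\LL':=\LL\otimes\chi_1$ is de Rham. In particular, $\End_E(\LL)$ is de Rham.

We first show that $\LL'$ is $\Kbar$-semistable. The rank one $E$-local system $\delta:=\det\LL\otimes(\det\LL_x)^{-1}$ is trivial at $x$. So it is de Rham, and it is tame everywhere by Lemma \ref{lem:type}(1). Choose a finite extension $K_1/\breve K$ over which $\det\LL'_x$ is semistable. Then $\det\LL'=\delta\otimes\det\LL'_x$ is tame at every classical point $y$ of $X_{K_1}$.

Fix such a point $y$. The module $D:=\Dpst(\LL'_y)$ is free of rank $n$ over $E'\otimes_{\QQ_p}F$, and its endomorphism algebra is $E'\otimes_E\Dpst(\End_E\LL_y)$. Hence $\Dpst(\End_E\LL_y)$ is a product of central simple $F$-algebras of degree $n$, each stable under inertia. Such an algebra has no $F$-automorphism of order $p$. Indeed, it would be conjugation by an element $g$ with $g^p=c\in F^\times$. The reduced norm shows that $c^n$, and hence $c$, is a $p$-th power, so we may assume that $g^p=1$. The minimal polynomial of $g$ has degree at most $n<p-1$, so $g=1$.

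Therefore wild inertia acts on $D$ by scalars, which have $p$-power order. Their $n$-th powers are trivial because $\det\LL'_y$ is tame. So $\LL'_y$ is tame. By Theorem \ref{thm:tame}, $\LL'$ is semistable over a finite Galois extension $K'/\breve K$.

The operator $N$ and the elements of $\Gal(K'/\breve K)$ are $E'$-linear endomorphisms of the isocrystal $\Est(\LL'_{K'})$. They give $E'$-linear horizontal endomorphisms of $\DdR(\LL'_{K'})$. Since $X$ is proper, the de Rham comparison theorem \cite[Theorem 8.4]{Sch13} shows that the space of such endomorphisms has dimension
\[
\dim_{\QQ_p}H^0\big(\cX_{\Kbar},\End_{E'}(\LL'[1/p])\big)=[E':\QQ_p]
\]
over $K'$. So this space is $E'\otimes_{\QQ_p}K'$. It follows that $N=0$, and that the inertia group $I_K$ acts on $\Dpst(\LL'_x)$ by scalars in $E'\otimes_{\QQ_p}F$. These commute with $\varphi$, so they define a character $\theta\colon I_K\to E'^{\times}$ of finite order.

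The action of $I_K$ on $\Dpst(\LL'_x)$ extends to an $E'$-linear action of $G_K$. So $\theta$ is invariant under conjugation, and it extends to a character of $G_K\simeq I_K\rtimes\widehat\ZZ$ of finite order. The twist $\LL'\otimes\theta^{-1}$ is $\Kbar$-semistable and crystalline at $x$. It is crystalline by Proposition \ref{prop:constancy}(3).
\end{proof}

\section{Shankar's conjecture in small rank}\label{sec:shankar}

In ranks $p-1$ and $p$, a de Rham local system need not be $\Kbar$-semistable. We use instead the following statement, which only asks for tameness where the monodromy operator is non-zero.

\begin{thm}\label{thm:dichotomy}
Let $\LL$ be a de Rham local system on $X$. Assume that at each classical point $\LL$ is tame or potentially crystalline. Then $\LL$ is potentially crystalline either at all classical points or at none.
\end{thm}

\begin{cor}\label{cor:shankar}
An $E$-local system $\LL$ on $X$ of rank $n\leqslant p$ which is potentially crystalline at one classical point is so at all classical points.
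\end{cor}
\begin{proof}
By Theorem \ref{thm:known}(1), $\LL$ is de Rham. By Lemma \ref{lem:type}(2), Theorem \ref{thm:dichotomy} applies to $\End_E(\LL)$. A nilpotent operator $N$ vanishes if and only if $\mathrm{ad}(N)$ does. So $\LL$ and $\End_E(\LL)$ are potentially crystalline at the same points.
\end{proof}

\subsection{The potentially crystalline locus}

\begin{lem}\label{lem:node}
Let $\fY$ be an affine formal curve which is \'etale over $\Spf O_K\langle x_1,x_2\rangle/(x_1x_2-\pi)$. Assume that its special fibre consists of two irreducible curves $C_i=\{x_i=0\}$ meeting at one point $s$. Let $\LL$ be a semistable local system on $Y$. Let $\Sigma$ be the set of classical points of the open annulus $]s[$ at which $\LL$ is crystalline. Then one of the following holds:
\begin{enumerate}
\item $\Sigma$ is empty;
\item $\Sigma$ is the set of classical points of one circle $|x_1|=c$;
\item $\LL$ is crystalline at all classical points of $Y$.
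\end{enumerate}
\end{lem}
\begin{proof}
By definition, $\LL$ is associated with a locally free $F$-isocrystal $\cF$ on the absolute log crystalline site of the special fibre. The log structure has the chart $\NN^2$ given by $x_1,x_2$. Association is preserved by pullback \cite[Section 5.1]{GY24}. So for a classical point $y$, the $(\varphi,N)$-module $\Dst(\LL_y)$ is given by the pullback of $\cF$ to the log point $(\Spec k,\NN)$ of $O_{K(y)}$. Up to normalisation, $N$ is the logarithmic connection on the value of this pullback at $(\Spf W(k),\,1\mapsto0)$.

Lift $C_1$ to a formal curve $\fC$ \'etale over $W(k)\langle x_2\rangle$, with the log structure sending the generators of $\NN^2$ to $0$ and $x_2$. Evaluating $\cF$ on $\fC$ gives a vector bundle $M$ on its generic fibre with an integrable logarithmic connection
\[
\nabla=\nu\,d\log x_1+\nabla_2\,d\log x_2.
\]
Here $\nu$ is linear and commutes with $\nabla_2$. Let $N_1$ and $N_2$ be the endomorphisms induced by $\nu$ and $\nabla_2$ on $M/x_2M$.

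Let $y$ specialise to a point of $C_1$, and let $a_i$ be the normalised valuation of $x_i(y)$ in $K(y)$. The map from the log point of $y$ to $C_1$ lifts to a map $(\Spf W(k),\,1\mapsto0)\to\fC$. It pulls $d\log x_i$ back to $a_i$ times the standard generator. So the monodromy operator of $\LL_y$ is $a_1N_1+a_2N_2$ if $y\in\,]s[$. Otherwise $a_2=0$, and it is $a_1$ times a fibre of $\nu$.

If $(N_1,N_2)\neq(0,0)$, then $a_1N_1+a_2N_2$ vanishes for at most one ratio $a_1/a_2$, and we are in case (1) or (2). Suppose that $N_1=N_2=0$, so that $\LL$ is crystalline throughout $]s[$. If $\nu\neq0$, write $\nu=\nu_mx_2^m+\cdots$ in a formal basis at $x_2=0$, with $\nu_m\neq0$ and $m\geqslant1$. The relation $[\nabla_2,\nu]=0$ gives $m\nu_m+[N_2,\nu_m]=0$, a contradiction. So $\nu=0$, and $\LL$ is crystalline at all points specialising to $C_1$. The same argument applies to $C_2$, and we are in case (3).
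\end{proof}

We now use the local monodromy theorem \cite[Theorem 5.1]{DMY26}, \cite[Theorem 1.4]{Du26}. It says that for a de Rham local system $\LL$ on a smooth rigid curve, each point of the adic space has an open neighbourhood $U$ with a finite \'etale surjection $Y\to U$ such that $\LL$ is semistable at all classical points of $Y$.

\begin{prop}\label{prop:locus}
Let $\LL$ be a de Rham local system on the closed unit disc $B$. After a finite extension of $K$, there is a quasi-compact open $\Omega\subset B$ whose classical points are exactly those at which $\LL$ is potentially crystalline.
\end{prop}
\begin{proof}
By the theorem just quoted and quasi-compactness, there is an \'etale surjection $Y\to B$, with $Y$ affinoid, such that $\LL|_Y$ is semistable at all classical points. After a finite extension of $K$, the curve $Y$ has a regular, strictly semistable formal model $\fY$ (see \cite{vdP80, BL85}). By Theorem \ref{thm:known}(3), $\LL|_Y$ is semistable with respect to $\fY$.

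Let $Z$ be the set of closed points of the special fibre of $\fY$ on whose tube $\LL$ is crystalline at all classical points. By Proposition \ref{prop:constancy}(2), each connected component of the smooth locus is contained in $Z$ or disjoint from it. By Lemma \ref{lem:node}, if $Z$ contains a node, then it contains a neighbourhood of that node. So $Z$ is open. By the same lemma, the crystalline locus in $Y$ is the union of the tube of $Z$ and finitely many circles. This is a quasi-compact open of $Y$. As \'etale maps are open, we may take $\Omega$ to be its image in $B$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dichotomy}}

The hypothesis is preserved by pullback and by finite extensions of $K$. Suppose that $\LL$ is not potentially crystalline at a point $x$, which we may assume to be rational. We show that it is potentially crystalline nowhere. For curves we show that $\LL$ is $\Kbar$-semistable, which suffices by Proposition \ref{prop:constancy}(2).

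\medskip
\emph{Step 1: $X$ is the closed unit disc.} We may assume that $x=0$. Let $\Omega$ be as in Proposition \ref{prop:locus}. For $0<r\leqslant1$, let $\xi_r$ be the Gauss point of the closed disc $B(r)$ of radius $r$ around $0$, and put
\[
S:=\{r\in(0,1] : \xi_r\in\Omega\}.
\]
The set $\Omega$ is a finite union of rational domains, each given by finitely many inequalities $|f|\leqslant|g|$. This has two consequences. First, for $r\in|\Kbar^\times|$, the set $\Omega$ contains all but finitely many residue discs of $B(r)$ if $r\in S$, and meets only finitely many of them if $r\notin S$. Second, as $0\notin\Omega$, the set $S$ is bounded away from $0$, and it is a finite union of closed intervals with endpoints in $|\Kbar^\times|$.

Let $r\in|\Kbar^\times|\cap(0,1]$ with $r\notin S$. Then $\LL$ is tame on $B(r)$ outside finitely many residue discs. By Theorem \ref{thm:tame}(1), it is $\Kbar$-semistable on $B(r)$. So it is enough to prove that $S$ is empty.

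Otherwise, let $r_0\in|\Kbar^\times|$ be the minimum of $S$. For every $r<r_0$ in $|\Kbar^\times|$, Proposition \ref{prop:constancy}(1) shows that $\DdR(\LL)$ has a horizontal basis on the open disc of radius $r$. Hence it has one on the open disc of radius $r_0$, which is a residue disc of $B(r_0)$. By Lemma \ref{lem:dwork} and Theorem \ref{thm:tame}(2), $\LL$ is $\Kbar$-semistable on $B(r_0)$. As it is not potentially crystalline at $0$, it is not so at any point of $B(r_0)$. This contradicts $r_0\in S$.

\medskip
\emph{Step 2: $\fX$ is a curve.} Apply Step 1 to the closed discs around $x$ inside the residue disc of $x$. As above, it follows that $\DdR(\LL)$ has a horizontal basis on that residue disc. By Lemma \ref{lem:dwork} and Theorem \ref{thm:tame}(2), $\LL$ is $\Kbar$-semistable.

\medskip
\emph{Step 3: the general case.} After a finite extension of $K$, two classical points of one residue polydisc lie in the image of a closed disc under an affine-linear map. So by Step 1, potential crystallinity at a point depends only on its specialisation.

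Any two closed points of an affine open of the special fibre lie in the image of a smooth connected affine curve $C$ over $k$. We may lift $C$ to a smooth formal curve $\fC$ over $O_K$, and then lift the map to $\fC\to\fX$, because $\fX$ is smooth. By Step 2, the property is the same over the two points. Any two non-empty opens of the special fibre meet, so it is the same over all closed points. \qed

\section{Counterexamples}\label{sec:counter}

In this section $p$ is any prime, $\ell$ is a prime not dividing $p(p^2-1)$, and $K$ is a finite extension of $\QQ_p(\mu_{p\ell})$ which we enlarge when needed. We prove the following:

\begin{thm}\label{thm:counter}
For suitable $K$, there are a smooth projective curve $\cX$ over $O_K$ with geometrically connected fibres, a non-constant map $t\colon\cX_K\to\PP^1_K$, and an abelian scheme $A$ over $\cX_K$ with the following property. For every closed point $y$ with $t(y)\neq0,1,\infty$,
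\[
A_y\text{ has potentially good reduction}\iff|t(y)-1|\geqslant1.
\]
Moreover, for $E=\QQ_p(\mu_\ell)$, some direct summand of $T_pA\otimes_{\ZZ_p}O_E$ of rank $p+1$ is potentially crystalline at some closed points and not at others.
\end{thm}

\subsection{A family of cyclic covers}

For $t\neq0,1$ in a field of characteristic zero, let $C_t$ be the smooth projective curve defined by \eqref{eq:curve}, and let $J_t$ be its Jacobian. (Families of this kind are studied over the complex numbers in \cite{DM86}.) Write $\Lambda$ for the set of the $p$ roots of $z^p=t$. The right-hand side of \eqref{eq:curve} has the following orders:
\[
\begin{array}{c|cccc}
\text{point}&0&\lambda\in\Lambda&1&\infty\\ \hline
\text{order}&1&1&-p&-1
\end{array}
\]
So $C_t\to\PP^1$ is totally ramified at $p+3$ points and unramified elsewhere, and $C_t$ has genus $(\ell-1)(p+1)/2$. The branch points are distinct for all $t\neq0,1$. Hence the $J_t$ form an abelian scheme $J$ over $\PP^1_K\setminus\{0,1,\infty\}$, with an action of $\mu_\ell$.

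We compute its reduction with Lemma \ref{lem:cluster}. A \emph{cluster} is a set of at least $2$ and at most $p+1$ branch points cut out by a disc of the affine line. Its \emph{weight} is the sum of the orders of its points.

\begin{lem}\label{lem:char0}
For $t=\tau^p$, $t=\tau^{-p}$ and $t=1+\tau$, the abelian variety $J_t$ has good reduction over $\Kbar((\tau^{1/\ell}))$, with respect to the $\tau$-adic valuation.
\end{lem}
\begin{proof}
In each case all branch points are rational over $\Kbar((\tau))$, and the $p$-th roots of unity are distinct in the residue field. So there is exactly one cluster. For $t=\tau^p$ it is $\{0\}\cup\Lambda$, of weight $p+1$. For $t=\tau^{-p}$ it is $\{0,1\}$, of weight $1-p$. For $t=1+\tau$ it is $\{1,(1+\tau)^{1/p}\}$, of weight $1-p$. None of these weights is divisible by $\ell$, and we conclude by Lemma \ref{lem:cluster}.
\end{proof}

\begin{lem}\label{lem:charp}
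For $t\in\Kbar\setminus\{0,1\}$, the abelian variety $J_t$ has potentially good reduction, with respect to the $p$-adic valuation, if and only if $|t-1|\geqslant1$.
\end{lem}
\begin{proof}
Suppose that $|t-1|<1$. Then $z^p-t$ reduces to $(z-1)^p$. So the disc $|z-1|<1$ cuts out the cluster $\{1\}\cup\Lambda$, of weight $-p+p=0$.

Suppose that $|t-1|\geqslant1$. The elements of $\Lambda$ have absolute value $|t|^{1/p}$, and any two of them are at distance $|\zeta_p-1|\,|t|^{1/p}<|t|^{1/p}$. So the complete list of clusters is:
\[
\begin{array}{c|c|c}
&\text{clusters}&\text{weights}\\ \hline
|t|=|t-1|=1&\Lambda&p\\
|t|<1&\Lambda,\ \{0\}\cup\Lambda&p,\ p+1\\
|t|>1&\Lambda,\ \{0,1\}&p,\ 1-p
\end{array}
\]
None of these weights is divisible by $\ell$. In both cases we conclude by Lemma \ref{lem:cluster}, applied over $\breve K(\Lambda)$.
\end{proof}

\subsection{The base curve}

By Lemma \ref{lem:char0}, we need a curve with good reduction and a function on it whose zeros and poles have order divisible by $p$. An ordinary elliptic curve provides one.

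Let $\cY$ be an elliptic curve over $O_K$ with ordinary special fibre and origin $Q_0$. After enlarging $K$, there is a section $Q_1$ of order $p$ with non-zero reduction. Choose a rational function $t$ on $\cY$ with divisor $pQ_1-pQ_0$, scaling it so that the divisor has no vertical component. As $Q_0$ and $Q_1$ are disjoint, $t$ defines a morphism $\cY\to\PP^1_{O_K}$ of degree $p$.

\begin{lem}\label{lem:etale}
The morphism $t$ is \'etale at all points of the special fibre outside $Q_0\cup Q_1$. After enlarging $K$, the divisor $t^{-1}(1)$ is a sum of sections $Q_2,\ldots,Q_{p+1}$, and $Q_0,\ldots,Q_{p+1}$ are pairwise disjoint.
\end{lem}
\begin{proof}
Denote reductions by bars. The function $\bar t$ is not a $p$-th power, because $\overline Q_1-\overline Q_0$ is not a principal divisor. So $d\bar t/\bar t\neq0$. This form has no poles, since all zeros and poles of $\bar t$ have order divisible by $p$. A non-zero regular differential on an elliptic curve vanishes nowhere, which proves the first claim. It follows that $t^{-1}(1)$ is finite \'etale over $O_K$, which gives the second.
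\end{proof}

\begin{prop}\label{prop:sharp}
There is a $\ZZ_p$-local system of rank $p-1$ on $\cY_K$ which is trivial at one $K$-point and not semistable at another.
\end{prop}
\begin{proof}
We argue in the spirit of \cite{LL21}. Adjoining $t^{1/p}$ defines a finite \'etale cover $f$ of $\cY_K$ of degree $p$. Let $\LL$ be the kernel of the trace map $f_*\ZZ_p\to\ZZ_p$. It is trivial at $Q_2$. By Lemma \ref{lem:etale} and Hensel's lemma, there is $y\in\cY(K)$ with $t(y)=1+\pi$. The polynomial $(1+Z)^p-1-\pi$ is Eisenstein, so inertia acts on $\LL_y$ through a non-trivial finite group. Hence $\LL_y$ is not semistable.
\end{proof}

\begin{lem}\label{lem:base}
After enlarging $K$, there is a smooth projective curve $\cX$ over $O_K$ with geometrically connected fibres and a finite map $\cX\to\cY$ with the following property: the map $t\colon\cX_K\to\PP^1_K$ has ramification index $p\ell$ at all points above $0$ and $\infty$, and $\ell$ at all points above $1$.
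\end{lem}
\begin{proof}
As $\ell$ is odd, there are integers $m_0,\ldots,m_{p+1}$ prime to $\ell$ whose sum is divisible by $\ell$. The group $\cY(\Kbar)$ is $\ell$-divisible. So after enlarging $K$, there is a rational function $h$ on $\cY$ whose divisor has no vertical component and is congruent to $\sum m_iQ_i$ modulo $\ell$.

Let $\cX$ be the normalisation of $\cY$ in the field obtained by adjoining $h^{1/\ell}$. Since $\ell\neq p$, the map $\cX\to\cY$ is \'etale outside the disjoint sections $Q_i$. \'Etale locally near $Q_i$, it is given by adjoining an $\ell$-th root of a local equation of $Q_i$. So $\cX$ is smooth over $O_K$, and the cover is totally ramified along each $Q_i$. This gives the ramification indices and the connectedness of the geometric fibres.
\end{proof}

\subsection{Proof of Theorem \ref{thm:counter}}

Take $\cX$ and $t$ from Lemma \ref{lem:base}, and let $A$ be the N\'eron model over $\cX_K$ of the generic fibre of $t^*J$. It agrees with $t^*J$ outside $t^{-1}\{0,1,\infty\}$.

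Consider a geometric point above $0$, $\infty$ or $1$. By Lemma \ref{lem:base}, the completed local field there is $\Kbar((\tau^{1/\ell}))$, with $t=\tau^p$, $\tau^{-p}$ or $1+\tau$ respectively. By Lemma \ref{lem:char0} and the criterion of N\'eron--Ogg--Shafarevich, $A$ has good reduction at this point. So $A$ is an abelian scheme over the projective curve $\cX_K$. For $t(y)\neq0,1,\infty$ we have $A_y=J_{t(y)}$, and the first claim follows from Lemma \ref{lem:charp}. Both cases occur, because $t$ is surjective.

An abelian variety over a $p$-adic field has potentially good reduction if and only if its rational $p$-adic Tate module is potentially crystalline \cite{CI99}. The field $E=\QQ_p(\mu_\ell)$ is unramified, and the action of $\mu_\ell$ gives a decomposition
\[
T_pA\otimes_{\ZZ_p}O_E=\bigoplus_{\psi\neq1}\LL_\psi
\]
over the non-trivial characters of $\mu_\ell$. Indeed, $C_t/\mu_\ell=\PP^1$, so the first rational homology of a complex fibre is a vector space over $\QQ(\mu_\ell)$. Its dimension is $p+1$, hence each $\LL_\psi$ has rank $p+1$. At a point with $t(y)\neq0,\infty$ and $|t(y)-1|\geqslant1$, all the $\LL_\psi$ are potentially crystalline. At a point with $0<|t(y)-1|<1$, at least one of them is not. \qed

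\begin{rem}
For $p=2$ and $\ell=5$, the curve $\cX$ has genus $9$ and $A$ has relative dimension $6$. For every $p$, the local system $T_pA$ is potentially crystalline outside finitely many residue discs. So potential crystallinity, unlike crystallinity, does not extend from a dense open formal subscheme.
\end{rem}

\appendix
\section{Some technical lemmas}

\subsection{Radius of convergence}

\begin{lem}\label{lem:dwork}
Let $\fC$ be a smooth connected formal curve over $O_K$, and let $M$ be a vector bundle with connection on $C$. If $M$ has a horizontal basis on one residue disc, then it is convergent over a non-empty open of $\fC$.
\end{lem}
\begin{proof}
We shrink $\fC$ around the given closed point. We may assume that $\fC=\Spf R$, that $z\in R$ is an \'etale coordinate vanishing at that point, and that $M$ is free of rank $r$. For the last point, note that a reflexive $R$-lattice in $M$ is locally free, as $R$ is regular of dimension two.

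Let $G_s$ be the matrices over $R[1/p]$ such that horizontal sections satisfy $d^sY/dz^s=G_sY$. Write $\|\cdot\|$ for the supremum norm on $C$, and $|\cdot|_\rho$ for the Gauss norm of radius $\rho<1$ on the given residue disc. Since $R/\pi\to k[[z]]$ is injective, we have $\|G_s\|=\lim_{\rho\to1}|G_s|_\rho$.

For $\rho<1$ in $|\Kbar^\times|$, the system has a full set of solutions on the closed disc of radius $\rho$, and hence on its generic open disc. The Dwork--Robba theorem \cite[Theorem IV.3.1]{DGS94} then gives
\[
\rho^s\,|G_s/s!|_\rho\leqslant s^{r-1}\max_{0\leqslant i<r}\rho^i|G_i|_\rho\qquad(s\geqslant r).
\]
Letting $\rho\to1$ for fixed $s$, we get $\|G_s/s!\|\leqslant s^{r-1}\max_{i<r}\|G_i\|$. So for every classical point $y$, the Taylor series $\sum_sG_s(y)(z-z(y))^s/s!$ converges on the residue disc of $y$. Its determinant is a non-zero solution of a linear equation of order one, so it has no zeros. Thus the series defines a horizontal basis.
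\end{proof}

\subsection{Reduction of cyclic covers}

The following is a special case of the theory of admissible covers (see \cite{BW17}). We give the proof, since the counterexample rests on it.

Let $H$ be a complete discretely valued field with uniformiser $\varpi$ and algebraically closed residue field, and let $\ell$ be a prime invertible in $O_H$. Let $f\in H(z)$ have divisor $\sum_{b\in B}e_b[b]$, where $\infty\in B\subset\PP^1(H)$, $\#B\geqslant3$, and no $e_b$ is divisible by $\ell$. A \emph{cluster} is a subset $S\subset B$ cut out by a disc of the affine line, with $2\leqslant\#S\leqslant\#B-2$. Its \emph{weight} is $e(S):=\sum_{b\in S}e_b$.

\begin{lem}\label{lem:cluster}
The Jacobian of the curve $w^\ell=f(z)$ has semistable reduction over $H':=H(\varpi^{1/\ell})$. It has good reduction over $H'$ if no cluster has weight divisible by $\ell$. Otherwise, it does not have potentially good reduction.
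\end{lem}
\begin{proof}
Let $\mathcal{P}$ be the stable model of the marked curve $(\PP^1,B)$. Its special fibre is a tree of projective lines whose nodes correspond bijectively to clusters, the node of $S$ separating $S$ from $B\setminus S$. Let $\mathcal{C}$ be the normalisation of $\mathcal{P}_{O_{H'}}$ in the function field of the curve. All elements of $H^\times$ are $\ell$-th powers in $H'$, and all units of the completed local rings of $\mathcal{P}$ at closed points are $\ell$-th powers.

At a smooth point of the special fibre, $f$ is the product of a constant, a unit and possibly $u^{e_b}$, where $u$ is an equation of the section $b$. So $\mathcal{C}$ is smooth above this point. It is totally ramified if the point is marked, and \'etale otherwise.

At the node of $S$, the completed local ring is $O_H[[u,v]]/(uv-\varpi^d)$, where $u$ is a constant multiple of $z-b$ for some $b\in S$. There $f$ is the product of a constant, a unit and $u^{e(S)}$. If $\ell\mid e(S)$, the cover splits and $\mathcal{C}$ has $\ell$ nodes above this point. Otherwise it has exactly one, with completed local ring $O_{H'}[[u',v']]/(u'v'-\varpi^{d/\ell})$, where $u'=u^{1/\ell}$.

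So $\mathcal{C}$ is semistable. By \cite[Sections 9.2 \& 9.7]{BLR90}, the Jacobian has semistable reduction over $H'$, and its toric rank is the first Betti number of the dual graph of $\mathcal{C}$. This rank does not change under further extensions.

If no weight is divisible by $\ell$, then every node and every component of the special fibre of $\mathcal{P}$ has exactly one preimage, and the dual graph is a tree. Suppose that $\ell\mid e(S)$. Each of the two subtrees meeting at the node of $S$ contains a marked point, so its preimage is connected. These two preimages meet in $\ell\geqslant2$ nodes, and the dual graph contains a cycle.
\end{proof}

\end{document}
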